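\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\Zg}{\mathfrak{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tg}{\mathfrak{t}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Hr}{\mathrm{H}}
\newcommand{\Sr}{\mathrm{S}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\wh}{\widehat}
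\newcommand{\wt}{\widetilde}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\cdet}{cdet}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthma}{Theorem A}
\newtheorem*{mthmb}{Theorem B}
\newtheorem*{mthmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

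\begin{document}

\title{\Large\bf The derived center at the critical level\\
for the Lie superalgebra $\gl(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the self-extensions of the critical level vacuum module over the
affinization of $\gl(m|n)$, for all $m,n$ and in all cohomological degrees.
They are given by the Hodge cohomology of the smooth locus of a determinantal
scheme of pseudo-differential operators or, equivalently, by an explicit complex of
$\GL_{\min(m,n)}$-equivariant differential forms. This is the super counterpart of
the Frenkel--Teleman theorem. In contrast with the even case, the algebra is not
generated in degrees $0$ and $1$. The degree zero part of the result is the
Molev--Ragoucy conjecture on the generators of the center.
\end{abstract}

\section{Introduction}

Consider the vacuum module at the critical level over the affinization of a complex
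simple Lie algebra. Its endomorphisms form the center of the corresponding vertex algebra,
and Feigin and Frenkel~\cite{ff} identified them with the functions on the space of opers on
the formal disc. Frenkel and Teleman~\cite{ft} determined the whole algebra of
self-extensions, the {\em derived center}: it consists of the differential forms on the same space.
Their theorem quantizes the strong Macdonald theorem of Fishel, Grojnowski and
Teleman~\cite{fgt}. It was followed by the equivalence of Frenkel and Gaitsgory~\cite{fg:s}
between spherical modules and sheaves on unramified opers.

Much less is known for Lie superalgebras. Molev and Ragoucy~\cite{mr} constructed central
elements for $\gl(m|n)$ and conjectured that they generate the center. This was proved for
$\gl(1|1)$ by Molev and Mukhin~\cite{mm}, who also found a connection with plane partitions,
for $\gl(2|1)$ by Adamovi\'c and Nakatsuka~\cite{an}, and for $\gl(m|1)$ by Adamovi\'c, Feigin
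and Nakatsuka~\cite{afn}. The last paper raises the problem of relating spherical modules
to sheaves on a space of pseudo-differential operators. The first invariant which such a
relation has to explain is the derived center. To our knowledge it has not been computed for
any $m,n\geq1$, and we compute it here for all $m$ and $n$.

\subsection{The vacuum module and its cohomology}

Let $\g=\gl(m|n)$. By symmetry we may assume $m\geq n\geq1$, and we set $\de=m-n$.
The element $H=\sum_{i>m}E_{ii}$ defines a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$, where
$\g_0$ is the Lie algebra of $G_0=\GL_m\times\GL_n$ and $\g_1$ is the lower left block.
We write $g[r]=gt^r$. A $\wh\g$-module will always be a smooth module at the critical level,
so that
\[
\big[g[r],g'[s]\big]=[g,g'][r+s]+r\,\de_{r,-s}\,\kappa(g,g'),\qquad
\kappa(g,g')=(n-m)\str(gg')+\str g\,\str g'.
\]
It is {\em spherical} if the action of $\g_0[t]$ integrates to $G_0[[t]]$. The parity of a
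vector is taken to be its $H[0]$-eigenvalue modulo $2$. Let $V$ be the vacuum module, graded by
the {\em energy}, $\deg g[-r]=r$. For a spherical module $M$ denote by $C(M)$ the complex of
continuous cochains of $\g[[t]]$ relative to $\g_0$ with values in $M$, and by $\Hr^\bullet(M)$ its
cohomology. By the Shapiro lemma, $\Hr^\bullet(M)=\Ext^\bullet(V,M)$ in the category of
spherical modules. Thus the derived center is
\[
\Hr^\bullet(V)=H^\bullet\big(\g[[t]],\g_0;V\big)=\Ext^\bullet(V,V).
\]
It is a graded commutative algebra whose degree zero part is the center $\z=V^{\g[t]}$.
Deforming $\kappa$ to $\kappa+\epsilon\str(gg')$ with $\epsilon^2=0$ gives a vertex superalgebra
$V^\epsilon$ and a connecting map $d:\z\to\Hr^1(V)$. As in \cite{ft}, this map extends to a
homomorphism from the algebra of K\"ahler forms,
\begin{equation}\label{ftmap}
\Om^\bullet_{\z}\to\Hr^\bullet(V);
\end{equation}
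see Section~\ref{sec:forms}. For a reductive Lie algebra it is an isomorphism by \cite{ft}.

Let $T$ be the translation operator, and form pseudo-differential operators in a symbol $\tau$
with $[\tau,a]=Ta$. Consider the matrix $Z=\big[\de_{ij}\tau+(-1)^{\bar\imath}E_{ij}[-1]\big]$, where
$\bar\imath$ is the parity of $i$.
Its Berezinian is the column determinant of the upper left block of $Z$ times the row determinant
of the lower right block of $Z^{-1}$. By \cite{mr}, all coefficients of
\[
L=\Ber Z=\tau^\de+b_{11}\tau^{\de-1}+b_{22}\tau^{\de-2}+\cdots
\]
belong to $\z$. (The series $\Ber(1+uZ)$ of \cite{mm,mr} is obtained from $u^\de L$ by
the substitution $\tau\mapsto\tau+u^{-1}$.)

\subsection{Main results}

Let $P$ be the algebra of polynomials in the even variables $T^ru_i$, $T^rx_a$ and $T^ry_a$, where
$r\geq0$, $1\leq i\leq\de$ and $1\leq a\leq n$. Give them the energies $i+r$, $\de+1+r$ and $r$,
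respectively. The group $\GL_n$ acts on $P$ by treating $(y_a)$ as a vector and $(x_a)$ as a
covector. It preserves the operator
\begin{equation}\label{lax}
\tau^\de+u_1\tau^{\de-1}+\dots+u_\de+\sum_{a=1}^nx_a\,\tau^{-1}y_a.
\end{equation}
Consider the algebra of equivariant forms with the components
\[
\Kc^{i,j}=\big(\Om_P^{\,i-j}\ot\Sr^j(\gl_n^*)\big)^{\GL_n}.
\]
Contraction with the vector fields of the $\gl_n$-action defines a differential
$\iota:\Kc^{i,j}\to\Kc^{i,j+1}$, and we denote its cohomology by $\Hr^{i,j}$.
For a fixed $i$ and a fixed energy this is a finite-dimensional complex.

\begin{mthma}
There are isomorphisms of modules over $\z\cong\Hr^{0,0}$,
\[
\Ext^k(V,V)\cong\bigoplus_{i+j=k}\Hr^{i,j},\qquad k\geq0.
\]
The filtration by $i$ is canonical and multiplicative. The associated graded algebra of
$\Ext^\bullet(V,V)$ is isomorphic to $\Hr^{\bullet,\bullet}$, and this isomorphism preserves the energy.
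\end{mthma}

The component of energy zero is the ring $\Sr(\gl_n^*)^{\GL_n}$ of Chern classes, so \eqref{ftmap} is never
surjective. Already for $\gl(1|1)$ there are further classes of positive energy outside its image; see
Example~\ref{ex:one}. The degree zero part of Theorem~A reads as follows.

\begin{mthmb}
There is an isomorphism of differential algebras $\z\cong P^{\GL_n}$ which takes $L$ to \eqref{lax}.
Hence the elements $T^rb_{kk}$ generate $\z$, as conjectured in \cite{mr}. The Hilbert--Poincar\'e
series of $\z$ counts the plane partitions $\pi$ with $\pi_{m+1,n+1}=0$.
\end{mthmb}

So $X=\Spec\z$ is the product of an affine space and the scheme of infinite matrices of rank at most $n$,
with the entries
\[
\gamma_{ij}=\sum_{a}T^ix_a\,T^jy_a,\qquad i,j\geq0.
\]
Its smooth locus $X^\circ$ is the open set where the rank equals $n$. Theorem~A will be
deduced from its geometric form.

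\begin{mthmc}
The map \eqref{ftmap} becomes an isomorphism over $X^\circ$, and
\[
\Ext^k(V,V)\cong\bigoplus_{i+j=k}H^j(X^\circ,\Om^i).
\]
Moreover, the fiber of $V$ at each $\CC$-point of $X^\circ$ is an irreducible $\wh\g$-module.
\end{mthmc}

In Section~\ref{sec:ext} we add to $V$ all its spectral flows along $H$. This spreads $V$ over a
resolution of singularities of $X$, which is a vector bundle over the Grassmannian of $n$-dimensional
subspaces of $\CC[[z]]$. Along each Schubert cell we get a Wakimoto module. Its cohomology is found in
Sections~\ref{sec:wak} and \ref{sec:cells} by applying the theorem of \cite{fg:s} to $\g_0$.
The cells are glued in Sections~\ref{sec:forms} and \ref{sec:hodge}. We determine the product
in Theorem~A only up to the filtration, and we do not treat the conjectures of \cite{mm}
on the classical limit.

Several ingredients have a history. The description of the center by $\GL_n$-invariants is suggested by the
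triality of Gaiotto and Rap\v{c}\'ak~\cite{gr}; see \cite{afn,cds} for related results and conjectures at the
critical level, and \cite{a} for a realization of $V$ by invariants in the case $m=n=1$.
Operators of the form \eqref{lax} come from rational reductions of the KP hierarchy~\cite{kr}, and
ratios of differential operators entered the super Gaudin model in \cite{hmvy}. The link between Schubert
cells, Wronskians and monodromy-free operators is that of \cite{mtv}.

\section{An extension of the vacuum module}\label{sec:ext}

The field of a vector $a$ in a vertex superalgebra is written as $a(z)=\sum a_{(j)}z^{-j-1}$.
If $a$ is central, then on the algebra itself $a(z)$ is the multiplication by $\sum a_iz^i$, where $a_i=T^ia/i!$.
A central element $p$ can be inverted by setting $(p^{-r}a)(z)=p(z)^{-r}a(z)$. Modules over the
localization are the modules on which the field $p(z)$ is invertible.

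\subsection{Regular sequences}

A sequence $a_0,a_1,\dots$ in a commutative ring is {\em regular on} a module $M$ if each $a_i$ acts
injectively on $M/(a_0,\dots,a_{i-1})M$. This property passes to direct sums, direct summands and
localizations. For a regular sequence of length $k$, the augmented \v{C}ech complex
\begin{equation}\label{cech}
M\to\bigoplus_iM[a_i^{-1}]\to\bigoplus_{i<j}M[a_i^{-1}a_j^{-1}]\to\cdots
\end{equation}
has cohomology only in the top degree $k$.

\begin{lem}\label{lem:depth}
Let $Q$ be a complex with $Q^p=0$ for $p<p_0$. Suppose that $a_0,\dots,a_{k-1}$ is regular on all its
terms and that the complexes $Q[a_i^{-1}]$ are acyclic. Then $H^p(Q)=0$ for $p<p_0+k$.
If $Q/(a_0,\dots,a_{k-1})Q$ is also acyclic, then so is $Q$.
\end{lem}

\begin{proof}
The complex $Q$ is quasi-isomorphic to its augmented \v{C}ech complex, which gives the first claim.
The quotient $Q_i=Q/(a_0,\dots,a_{i-1})Q$ is quasi-isomorphic to a Koszul complex of $Q$, so $a_i$ is
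locally nilpotent on $H^\bullet(Q_i)$. If $Q_{i+1}$ is acyclic, then $a_i$ is also bijective there, and so $Q_i$ is acyclic.
\end{proof}

\begin{lem}\label{lem:factor}
If the coefficients of a product of power series $b(z)c(z)$ form a regular sequence on $M$, then so do
the coefficients of $b(z)$.
\end{lem}

\begin{proof}
The ideal $(b_0,\dots,b_{k-1})$ contains a sequence of length $k$ regular on $M$. Hence the Koszul cohomology
of $b_0,\dots,b_{k-1}$ on $M$ vanishes below the degree $k$. As this holds for all $k$, the sequence is regular.
\end{proof}

Let $e_1,\dots,e_{mn}$ be a basis of $\g_1$ and $f_1,\dots,f_{mn}$ the dual basis of $\g_{-1}$.
Put $\Sr_0=\Sr\big(t^{-1}\g_0[t^{-1}]\big)$ and
\[
\Res=\det\big[\,[e_\al,f_\beta][-1]\,\big]\in\Sr_0.
\]
Let $E'$ and $E''$ be the two diagonal blocks of the matrix $\big[E_{ij}[-1]\big]$. Up to a sign, $\Res$ is
the resultant of the polynomials $\det(\zeta+E')$ and $\det(\zeta-E'')$.

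\begin{lem}\label{lem:res}
The sequence $(\Res_i)_{i\geq0}$ is regular on $\Sr_0$. If $a\in\z$ has energy $mn$ and its
symbol equals $\pm\Res$ modulo the odd generators, then $(a_i)$ is regular on $V$.
\end{lem}

\begin{proof}
By \cite{ef}, $\Sr_0$ is free over the algebra of differential polynomials in the coefficients of the two
characteristic polynomials, so we may work in that algebra. Denote the roots by $\al_i$ and $\beta_j$,
and use the lexicographic order with
\[
\al_1>\dots>\al_{\de+1}>\beta_1>\al_{\de+2}>\beta_2>\dots>\al_m>\beta_n.
\]
Then $\prod(\al_i-\beta_j)$ has the same leading monomial as the product of elementary symmetric polynomials
$\mathsf e_{\de+1}(\al)\cdots\mathsf e_m(\al)\,\mathsf e_1(\beta)\cdots\mathsf e_{n-1}(\beta)$.
So for suitable weights of the coefficients, the initial form of $\Res$ is a product of distinct variables.
Give the derivatives of each variable the same weight as the variable. The initial forms of the $\Res_i$ are then the
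coefficients of a product of independent generic power series. The first $k$ of them define a union of
coordinate subspaces of codimension $k$, which proves the first claim. For the second, pass to
the associated graded space for the PBW filtration and then for the filtration by the number of odd generators.
Both filtrations are finite in each energy.
\end{proof}

\subsection{Free fermions}

Let $V_0$ be the vacuum module at the critical level for $\g_0$, and let $\z_0$ be its center.
By \cite{cm,ct}, $\z_0$ is freely generated as a differential algebra by the coefficients of the column determinants
\[
D_1=\cdet(\tau+E'),\qquad D_2=\cdet\big(\tau-(E'')^t\big)=\tau^n-h\,\tau^{n-1}+\cdots.
\]
Here $h\in V_0$ is the current of $H$, and we write $h[r]$ for its modes.

Let $\Fc$ be the Fock space of odd fields $\psi_\al(z)=\sum\psi_\al[r]z^{-r-1}$ and
$\psi^*_\al(z)=\sum\psi^*_\al[r]z^{-r}$ for $1\leq\al\leq mn$, with
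$\big[\psi_\al[r],\psi^*_\beta[s]\big]=\de_{\al\beta}\de_{r,-s}$. Set $W(M)=M\ot\Fc$ for a $\wh\g_0$-module $M$, and
$W=W(V_0)$. The parabolic Wakimoto realization~\cite{qs} is a homomorphism of vertex superalgebras $\rho:V\to W$ of the form
\begin{equation}\label{wak}
e_\al\mapsto\psi_\al,\qquad
g\mapsto g+\sum_{\al,\beta}g_{\beta\al}:\psi_\beta\psi^*_\al:\,,\qquad
f\mapsto\sum_\al[e_\al,f]\ot\psi^*_\al+(\text{an element of }\Fc),
\end{equation}
where $f\in\g_{-1}$, $g\in\g_0$ and $[g,e_\al]=\sum g_{\beta\al}e_\beta$. It exists for every invariant form
on $\g$, depends polynomially on the form, and shifts the level of $\g_0$ by $-\tr_{\g_1}(gg')$.
In particular, $\rho$ extends to the deformations $V^\epsilon\to V_0^\epsilon\ot\Fc$.

\begin{lem}\label{lem:hc}
The map $\rho$ is injective, $W^{\g[t]}=\z_0$, and $\rho(L)=D_1D_2^{-1}$.
\end{lem}

\begin{proof}
Order the PBW monomials of $V$ with $\g_1$ on the left and $\g_{-1}$ on the right. The leading terms of their images
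for the PBW filtration of $V_0$ are linearly independent, because $\Res\neq0$.
A $\g_1[t]$-invariant of $W$ contains no $\psi^*$, and if it has $H$-weight zero, then it contains no $\psi$. This gives the
second claim.

It follows that $\rho$ agrees on $\z$ with the projection to $\U\big(t^{-1}\g_0[t^{-1}]\big)$ modulo the right
ideal generated by $t^{-1}\g_1[t^{-1}]$. This projection is multiplicative in $H$-weight zero.
By the Schur complement formula it takes the lower right block of $Z^{-1}$ to $(\tau-E'')^{-1}$.
The inverse of an invertible Manin matrix is a Manin matrix with the inverse column determinant~\cite{cfr}.
Applying this to $\tau-(E'')^t$ over the opposite algebra, we find that the row determinant of $(\tau-E'')^{-1}$ is $D_2^{-1}$.
\end{proof}

We now regard $V$ as a subalgebra of $W$. Let $R=P^{\SL_n}=\bigoplus_{j\in\ZZ}R_j$, where
$\GL_n$ acts on $R_j$ by $\det^j$. We call $j$ the {\em charge}. By classical invariant theory, $R$ is generated by the
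$T^ru_i$, the $\gamma_{ij}$, and the maximal minors of the matrices $[T^ry_a]$ and $[T^rx_a]$, which have charges $1$ and $-1$.
The first two families generate $R_0$. Since
\begin{equation}\label{tauy}
\tau^{-1}y_a=\sum_{j\geq0}(-1)^j\,T^jy_a\,\tau^{-j-1}\qquad\text{and}\qquad T\gamma_{ij}=\gamma_{i+1,j}+\gamma_{i,j+1},
\end{equation}
the coefficients of \eqref{lax} generate $R_0$ as a differential algebra. Let $w\in R_1$ and $\bar w\in R_{-1}$ be the
Wronskians of the $y_a$ and of the $x_a$, and set $\De=\bar ww=\det[\gamma_{ij}]_{0\leq i,j<n}$.

\begin{lem}\label{lem:chart}
There is an isomorphism of differential algebras $R[w^{-1}]\cong\z_0[w^{\pm1}]$, where $Tw=-hw$, which takes \eqref{lax} to $D_1D_2^{-1}$.
The adjoint operator $D_2^*$ annihilates $y_1,\dots,y_n$.
\end{lem}

\begin{proof}
A point of $\Spec P[w^{-1}]$ over a $\CC$-algebra is a tuple $(u,x,y)$ of power series in $z$ with $w(z)$ invertible;
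here $\tau=\partial_z$. To give $y$ is the same as to give the monic operator $D_2$ of order $n$ with $D_2^*y_a=0$ and an
invertible matrix of initial values. The $\tau^{-1}y_aD_2$ are differential operators. By \eqref{tauy} and the
invertibility of $w$, they form a basis of the module of differential operators of order less than $n$.
Let $D_1$ be the product of \eqref{lax} and $D_2$. Division with remainder shows that, for a fixed $y$, the map
$(u,x)\mapsto D_1$ is a bijection onto the monic operators of order $m$. Thus $\Spec P[w^{-1}]=\Spec\z_0\times\GL_n$, and it remains to take
$\SL_n$-invariants. The relation $Tw=-hw$ is Abel's identity.
\end{proof}

By these two lemmas $R_0\subset\z$. Since $h$ generates a central tensor factor of $W$, the space $\wt W=W[w^{\pm1}]$ is a
vertex superalgebra graded by the charge. It contains $R[w^{-1}]=\wt W^{\g[t]}$ as a central subalgebra.

\subsection{Spectral flow}

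Identify $\Fc$ with the vertex superalgebra of the lattice $\ZZ^{mn}$; see \cite{k}. Let $\si$ be the lattice translation
with $\si\vac=\psi^*_1\cdots\psi^*_{mn}$, acting on the second factor of $W$. Conjugation by $\si$ multiplies
$\psi_\al(z)$ by $\pm z$ and $\psi_\al^*(z)$ by $\pm z^{-1}$. So it is the spectral flow~\cite{l:s} along
$J=\sum:\psi_\al\psi_\al^*:$, which replaces $a(z)$, up to a sign, by the field of
\[
z^{J[0]}\exp\Big(-\sum_{r>0}J[r](-z)^{-r}/r\Big)\,a.
\]
We have $H=h+J$ with $h$ central, so $J[r]=H[r]$ on $W$ for $r\geq0$. Therefore, for $g\in\g_i$,
\begin{equation}\label{flow}
\si\,g[r]\,\si^{-1}=\pm g[r+i]+\de_{i,0}\,\de_{r,0}\,\kappa(H,g).
\end{equation}
Set $s_\pm=(w\si)^{\pm1}\vac$ and
\[
B=\bigoplus_{j\in\ZZ}w^j\si^jV\subset\wt W.
\]

\begin{prop}\label{prop:B}
{\rm(i)} The space $B$ is the vertex subalgebra generated by $V$ and $s_\pm$. It contains $R$, and $B[w^{-1}]=\wt W$.

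{\rm(ii)} The sequences $(w_i)$, $(\bar w_i)$ and $(\De_i)$ are regular on $B$.

{\rm(iii)} For every $\g[t]$-invariant vector $v$ in a $B$-module, $a\mapsto a_{(-1)}v$ is a homomorphism of $B$-modules.
\end{prop}

\begin{proof}
The formula for lattice vertex operators and the relation $Tw=-hw$ give
\begin{equation}\label{vo}
s_\pm(z)=(w\si)^{\pm1}z^{\mp H[0]}\exp\Big(\pm\sum_{r<0}\frac{H[r]}{r}z^{-r}\Big)\exp\Big(\pm\sum_{r>0}\frac{H[r]}{r}z^{-r}\Big).
\end{equation}
By \eqref{flow} and \eqref{vo}, $B$ is the space generated from $\vac$ by the modes of $\g$ and $s_\pm$. So it is the stated subalgebra.
Applying the $e_\al[0]$ to $s_+$ gives $w\in B$ and $w\psi_\al^*\in B$. Hence $B[w^{-1}]$ contains $\Fc$ and then, by \eqref{wak}, all of $\wt W$.

By \eqref{flow}, the vector $v_0=e_1[-1]\cdots e_{mn}[-1]\vac=\pm\si^{-1}\vac$ is killed by $t\g[t]$ and $\g_1$.
It spans the $\g_0$-module $\det\g_1$. The $\g$-module induced from this character of $\g_0\oplus\g_1$ is coinduced
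from the trivial character, so its line of $H$-weight zero is invariant. Thus
\[
\De'=f_1[0]\cdots f_{mn}[0]\,v_0\in\z\cap\si^{-1}V.
\]
The symbol of $\De'$ is $\pm\Res$ modulo the odd generators. The same holds for $\De$. Indeed,
$(-1)^j\gamma_{ij}$ is the coefficient of $\tau^{-1}$ in $\tau^iL\tau^j$, so the symbol of $\De$ in $\Sr_0$ is, up to a sign, the $n\times n$
Hankel determinant of the fraction $\det(\zeta+E')/\det(\zeta-E'')$, which is the resultant.
As $\si$ commutes with $\z$, Lemma~\ref{lem:res} shows that $(\De_i)$ and $(\De'_i)$ are regular on $B$.

Both $w$ and $w^{-1}\De'$ are central elements of $B$, so $(w_i)$ is regular by Lemma~\ref{lem:factor}.
If $a\in R_{-1}$, then $w_0a$ and $w_1a$ lie in $R_0\subset B$. The relation $w_1(w_0a)=w_0(w_1a)$ forces $w_0a\in w_0B$, that is, $a\in B$.
In particular $\bar w\in B$, and $(\bar w_i)$ is regular because $\De=\bar ww$. Since $\bar w$ acts injectively on $\wt W$, the same
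argument gives $R_1\subset B$. This proves (i) and (ii).

For (iii), note that $Ts_\pm=\mp H[-1]s_\pm$. Hence
\[
\partial_z\,s_\pm(z)v=\mp\sum_{r<0}H[r]z^{-r-1}\,s_\pm(z)v,
\]
which shows that $s_\pm(z)v$ has no pole. The vectors $a$ for which $a(z)v$ has no pole form a subalgebra, so they exhaust $B$.
Thus $v$ is vacuum-like, and (iii) follows; see \cite{l:v}.
\end{proof}

\section{Cohomology of Wakimoto modules}\label{sec:wak}

Fix $k\geq0$, and let $\Sc_k$ be the category of spherical $\wh\g_0$-modules at the critical level on which $h[0]=-k$.
For a finite-dimensional $G_0[[t]]$-module $E$ denote by $\VV(E)$ the induced $\wh\g_0$-module.
Regarding $\g_{-1}$ as an even space, put
\[
E^p=\Sr^p\big(\g_{-1}[t]\big)\ot\La^{k-p}\big(t\g_{-1}[t]\big),\qquad0\leq p\leq k.
\]
The algebra $A$ of symmetric polynomials in $t_1,\dots,t_k$ acts on $E^p$, and $H[r]$ acts as $-(t_1^r+\dots+t_k^r)$.
Being isomorphic to a graded direct summand of $\g_{-1}^{\ot k}[t_1,\dots,t_k]$, the $A$-module $E^p$ is free of finite rank.
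Let $A_+$ be the augmentation ideal and set $E^p_s=E^p/A_+^sE^p$.

For $M\in\Sc_k$ let $\Phi_s(M)$ be the space of vectors in $W(M)^{\g[t]}$ killed by all products of $s$
operators $h[r]$ with $r>0$. Then $\Hr^0(W(M))=\bigcup_s\Phi_s(M)$.

\begin{prop}\label{prop:res}
The functor $\Phi_s$ is represented by a graded module $M_s\in\Sc_k$ which has a graded resolution
\begin{equation}\label{resol}
0\to\VV(E_s^k)\to\dots\to\VV(E_s^1)\to\VV(E_s^0)\to M_s\to0.
\end{equation}
If $M$ is injective in $\Sc_k$, then $\Hr^p(W(M))=0$ for $p>0$.
\end{prop}

\begin{proof}
Use the Hochschild--Serre spectral sequence for the subalgebra $\mathfrak q[t]$, where $\mathfrak q=\g_0\oplus\g_1$.
The cohomology of $\g_1[t]$ with values in $\Fc$ is concentrated in degree zero. It is the exterior algebra in the
$\psi_\al[-j]$ with $j\geq1$, and $\psi_\al[-j]$ is dual to $f_\al t^j$. Taking the $H$-weights into account, we find that the
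first page has the terms
\[
\varinjlim_s\,H^{p'}\big(\g_0[[t]],\g_0;\Hom_\CC(E^p_s,M)\big)=\varinjlim_s\,\Ext^{p'}\big(\VV(E^p_s),M\big).
\]
The row $p'=0$ is the complex of cochains relative to $\mathfrak q[t]$. It computes $\Hr^0(W(M))$ for every $M$, and all of
$\Hr^\bullet(W(M))$ if $M$ is injective. In this row, $\Hom(\VV(E_s^p),M)$ is the subspace killed by the $s$-fold products of the $h[r]$ with $r>0$.
These operators commute with $\wh\g$, so the subspaces form a subcomplex, functorial in $M$. By the Yoneda lemma it comes from a complex
$\VV(E_s^\bullet)$. Let $M_s$ be its last cokernel. All claims will follow once we show that \eqref{resol} is exact.

By \eqref{wak}, $f[r]$ acts on $W(M)$ as $\sum_{\al,j}[e_\al,f][r-j]\ot\psi^*_\al[j]$ plus an operator on $\Fc$ alone.
The values of relative cochains contain no $\psi^*$, so only the terms with $j\geq1$ in this sum contribute to the differential.
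For such $j$, the operator $\psi^*_\al[j]$ is dual to the exterior multiplication by $f_\al t^j$. The terms with $j\leq r$ and the
operator on $\Fc$ do not raise the PBW degree in $\VV(E_s^\bullet)$. So the associated graded complex is
$Q=\Sr_0\ot E_s^\bullet$, and its differential is, up to a sign, the Koszul differential of the $\CC[[t]]$-linear map
\[
\phi:\g_{-1}[[t]]\to t\g_{-1}[[t]],\qquad f\mapsto\sum_\al\sum_{i\geq1}[e_\al,f][-i]\,f_\al t^i,
\]
with coefficients in $\Sr_0$. Observe that $\det(t^{-1}\phi)=\Res(t)$.

Take a homomorphism from $\Sr_0$ to a field which is nonzero on some $\Res_i$ with $i<k$. Over this field the cokernel of $\phi$ has
dimension less than $k$. Changes of bases over the power series ring act on the $E^p_s$, so we may assume that $\phi$ is diagonal with powers of $t$ as its entries.
Then $E^\bullet$ is a resolution of $\La^k(\operatorname{coker}\phi)=0$. A bounded exact complex of free $A$-modules splits, and so
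$E_s^\bullet$ is exact too. We have shown that, for $i<k$, all fibers of the finite free complex $Q[\Res_i^{-1}]$ are exact.
Hence this complex is acyclic. As $Q$ occupies the cohomological degrees from $-k$ to $0$, Lemmas~\ref{lem:depth} and \ref{lem:res}
show that it has cohomology only in degree zero. The same then holds for $\VV(E_s^\bullet)$.
\end{proof}

\begin{prop}\label{prop:rep}
The module $W(M_s)$ is the charge zero part of
\[
B^{(s)}=B[w_k^{-1}]\big/(w_0,\dots,w_{k-1})^s\,B[w_k^{-1}].
\]
Its vacuum vector corresponds to the identity map of $M_s$.
\end{prop}

\begin{proof}
The field $w(z)$ is invertible on $B^{(s)}$, since $w_k$ is invertible and the earlier coefficients are nilpotent. So $B^{(s)}$ is a $\wt W$-module.
Like any $W$-module, its charge zero part has the form $W(M')$. Here $M'$ is spherical, since $M'\ot\vac$ is a
$\g_0[t]$-submodule of $B^{(s)}$. The formula $h(z)=-w'(z)/w(z)$ shows that $M'\in\Sc_k$.

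Conversely, for $M\in\Sc_k$ and a variable $\varpi$ of charge one, $W(M)[\varpi^{\pm1}]$ is a $\wt W$-module with
\begin{equation}\label{wfield}
w(z)=\varpi\,z^k\exp\Big(\sum_{r<0}\frac{h[r]}rz^{-r}\Big)\exp\Big(\sum_{r>0}\frac{h[r]}rz^{-r}\Big).
\end{equation}
On $B^{(s)}$ this formula defines an invertible central operator $\varpi$, so $B^{(s)}=W(M')[\varpi^{\pm1}]$.
Therefore $\Hom(M',M)$ is the space of charge-preserving $B$-module maps $B^{(s)}\to W(M)[\varpi^{\pm1}]$.
The coefficient of $z^k$ in \eqref{wfield} is invertible. By Proposition~\ref{prop:B}(iii), such maps correspond to the vectors
$v\in W(M)^{\g[t]}$ killed by $(w_0,\dots,w_{k-1})^s$.

On the submodule generated by any invariant $v$, the field $w(z)$ has no pole. So there $z^k$ times the last factor of \eqref{wfield}
is a monic polynomial of degree $k$. Its lower coefficients generate the same ideal of operators as $w_0,\dots,w_{k-1}$, and also the same ideal as
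the $h[r]$ with $r>0$. Hence $M'$ represents $\Phi_s$.
\end{proof}

\section{Schubert cells and unramified opers}\label{sec:cells}

In this section we identify the modules $M_s$ and prove Theorem~B.

\subsection{A resolution of the determinantal scheme}

Let $Y$ be the quotient by $\GL_n$ of the open subset of $\Spec P$ on which $y_1(z),\dots,y_n(z)$ are linearly independent,
that is, $w(z)\neq0$. For a partition $\mu$ with at most $n$ parts put $l_a=\mu_a+n-a$. Let $p_\mu\in R_1$ be the minor formed by the
coefficients of $z^{l_1},\dots,z^{l_n}$ in the $y_a(z)$. The charts $U_\mu=\{p_\mu\neq0\}$ cover $Y$. On $U_\mu$ we use the normal form
\begin{equation}\label{normal}
y_a(z)=z^{l_a}+\sum_{j\notin\{l_1,\dots,l_n\}}y_{a,j}z^j,
\end{equation}
so that $p_\mu=1$. This chart is an affine space with the coordinates $y_{a,j}$ and the Taylor coefficients $x_{a,j}$ and $u_{i,j}$, where $j\geq0$.
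Their energies are $j-l_a$, $\de+1+j+l_a$ and $i+j$. None is zero, and exactly $|\mu|$ of them are negative.
The vanishing of the negative coordinates defines the cell $Y_\mu\subset U_\mu$. These cells partition $Y$, the order of $w(z)$ on $Y_\mu$ is $|\mu|$,
and it is smaller at all other points of $U_\mu$.

In particular, the condition $\ord w(z)\geq k$ has codimension $k$ in $\Spec P$. The same holds for $\bar w(z)$ and $\De(z)$.
So the sequences $(w_i)$, $(\bar w_i)$ and $(\De_i)$ are regular on $P$.

Fix $\mu$, and set $k=|\mu|$ and $U=U_\mu$. Let $O=\Oc(U)$ and $V_U$ be the charge zero parts of $R[p_\mu^{-1}]$ and $B[p_\mu^{-1}]$.
Put
\[
I=(w_0,\dots,w_{k-1})\subset O,\qquad O_s=O/I^s,\qquad\wh O=\varprojlim O_s.
\]
Denote by $\m\subset O$ the ideal of the origin and by $\tg=\m/\m^2$ the cotangent space.
The charge zero part of $B^{(s)}$ splits according to the cells with $|\mu|=k$. By Proposition~\ref{prop:rep} we get
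\begin{equation}\label{split}
M_s=\bigoplus_{|\mu|=k}M_s^\mu,\qquad V_U/I^sV_U=W(M_s^\mu).
\end{equation}

\subsection{The Frenkel--Gaitsgory equivalence}

Let $\Zg$ be the center of the completed enveloping algebra of $\wh\g_0$ at the critical level. It is topologically generated by the modes of $\z_0$,
and it is the algebra of functions on pairs $(D_1,D_2)$ of monic operators with coefficients in Laurent series.
The deformation of the level gives it a Poisson bracket. The {\em unramified} pairs are those for which both operators have a fundamental system of solutions
in Laurent series. They form a disjoint union of formal schemes labeled by the irreducible $G_0$-modules $\la$.
Let $\Zc^\la$ be the corresponding topological quotients of $\Zg$.

\begin{thm}[Frenkel and Gaitsgory \cite{fg:w,fg:s}]\label{thm:fg}
The category of spherical $\wh\g_0$-modules splits into blocks labeled by $\la$.

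{\rm(i)} The Drinfeld--Sokolov functor $\Psi$ is a $\Zg$-linear equivalence from the block $\la$ to the category of discrete $\Zc^\la$-modules.

{\rm(ii)} The Weyl module $\VV(\la)$ lies in the block $\la$, and $\Psi\VV(\la)$ is the algebra of functions on the reduced subscheme.

{\rm(iii)} The Poisson bracket identifies the normal bundle of the reduced subscheme with its cotangent bundle.
\end{thm}

The theorem is stated there for simple Lie algebras. It is evident for an abelian one, and we apply it to the factors of $\g_0$ in turn.
The functor $\Psi$ takes modules graded by the energy to graded $\Zg$-modules.

Let $\la$ be the summand $\Sr_\mu(\CC^m)\ot\Sr_\mu(\CC^n)^*$ of $\Sr^k(\g_{-1})$, which has multiplicity one, and put $\Zc=\Zc^\la$.
On the reduced subscheme the exponents of $D_2^*$ are $l_1,\dots,l_n$, and those of $D_1^*$ are $l_1+\de,\dots,l_n+\de,\de-1,\dots,0$.
Each of these operators is determined by its basis of solutions in the normal form analogous to \eqref{normal}. Now $j$ runs over $\ZZ$,
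and the coefficients of negative energy are nilpotent and almost all zero. Hence $\Zc$ is a graded polynomial algebra, completed along the
ideals generated by the elements of energy $\leq-r$. It has finitely many variables of each energy and none of energy zero.
The algebra $\wh O$ is of the same kind. The Nakayama lemma holds for discrete graded modules bounded below over the discrete quotients of such an algebra.
In particular, any homogeneous lift of a basis of its cotangent space at the origin is a coordinate system.
By Theorem~\ref{thm:fg}(iii), the Poisson bracket is nondegenerate on the cotangent space of $\Zc$ at the origin.

\begin{lem}\label{lem:emb}
The center $\Zg$ acts on the modules $M_s^\mu$ through a surjection $\Zc\to\wh O$. There is a homogeneous coordinate system of $\Zc$ consisting of
lifts of the coordinates of $U$ and of topological generators $\xi_1,\xi_2,\dots$ of the kernel. If $N$ is the graded space with the
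basis $\nu_1,\nu_2,\dots$ dual to the $\xi_i$, then $\ch N=\ch\tg$.
\end{lem}

\begin{proof}
The action of $\Zg$ is given by the pair $(D_1,D_2)$ of Lemma~\ref{lem:chart}, expanded over $O_s((z))$. The $y_a(z)$ form a
fundamental system for $D_2^*$. The substitution $\chi=D_2\eta$ and $\chi_a=(\tau^{-1}y_aD_2)\eta$ is an invertible gauge
transformation over $O_s((z))$. It turns the equation $D_1\eta=0$ into the system
\[
(\partial_z^\de+u_1\partial_z^{\de-1}+\dots+u_\de)\chi+\sum_ax_a\chi_a=0,\qquad\partial_z\chi_a=y_a\chi,
\]
which has no singularity. So the pair is unramified. At the origin $y_a=z^{l_a}$ and $D_1=\partial_z^\de D_2$, so the component is $\la$.
We obtain a homomorphism $\Zc\to\wh O$.

A first order deformation of the origin in $U$ can be recovered from $(D_1,D_2)$: the $y_a$ span the kernel of $D_2^*$, and then $D_1D_2^{-1}$
determines $u$ and $x$. Hence the homomorphism is surjective on the cotangent spaces, and therefore surjective. Complete lifts of the coordinates of
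$U$ to a coordinate system. Subtracting from each new coordinate a series in these lifts gives the $\xi_i$.

Put $\ell_2=\sum_aq^{l_a}$ and $\ell_1=q^\de\ell_2+1+q+\dots+q^{\de-1}$, and let the bar denote $q\mapsto q^{-1}$. The lists of coordinates give
\[
\ch\tg=(\bar\ell_2+q\ell_1)\sum_{j\geq0}q^j-\ell_2\bar\ell_2,\qquad
\ch\tg+\overline{\ch N}=(m+n)\sum_{j\in\ZZ}q^j-\ell_1\bar\ell_1-\ell_2\bar\ell_2.
\]
Adding the first expression to its conjugate yields the second.
\end{proof}

\begin{prop}\label{prop:rank}
There are isomorphisms $\Psi M_s^\mu\cong O_s$ compatible with the projections.
\end{prop}

\begin{proof}
Put $Q_s=\Psi M_s^\mu$. It is a graded $O_s$-module, and $Q_{s+1}/I^sQ_{s+1}=Q_s$. Let $-d_1,\dots,-d_k$ be the energies of the negative coordinates of $U$.
By Lemma~\ref{lem:emb}, exactly $k$ of the $\xi_i$ have positive energy, say $\xi_1,\dots,\xi_k$, and these energies are $d_1,\dots,d_k$.
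Let $O_+$ be the polynomial algebra in the positive coordinates of $U$, and let $\Zc_+=O_+[\xi_1,\dots,\xi_k]\subset\Zc$.
By Theorem~\ref{thm:fg}(ii), $\Psi\VV(\la)$ is free of rank one over $\Zc_+$.

Each $\VV(E_s^p)$ has a finite filtration by Weyl modules, and distinct partitions in \eqref{split} belong to distinct blocks.
So \eqref{resol} gives a resolution of $Q_s$ of length $k$ by graded free $\Zc_+$-modules of finite rank. Since $\xi_1,\dots,\xi_k$ kill $Q_s$, we have
\[
\Tor^{\Zc_+}_\bullet(Q_s,\CC)=\Tor_\bullet^{O_+}(Q_s,\CC)\ot\La^\bullet\CC^k.
\]
The left side vanishes in degree $k+1$. Hence $\Tor_1^{O_+}(Q_s,\CC)=0$, and $Q_s$ is free over $O_+$.

To find its rank, note that $\g_{-1}[t]=\g_{-1}\oplus t\g_{-1}[t]$ implies the identity of graded $G_0$-characters
$\sum_p(-1)^p\ch E^p=(-1)^k\ch\Sr^k(\g_{-1})$. The $E^p$ are free over $A$, whose generators have the energies $-1,\dots,-k$.
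Thus, up to a power of $q$, the graded rank of $Q_s$ over $O_+$ equals
\[
\ch(A/A_+^s)\,\prod_{i=1}^k\frac{q^{-i}-1}{1-q^{d_i}}.
\]
At $q=1$ this is $c\,\dim A/A_+^s$ with $c=k!/(d_1\cdots d_k)$.

Now set the positive coordinates equal to zero in $\wh O$ and in the $Q_s$, and pass to the limit. We get a power series ring
$\bar O$ in $k$ variables and a finitely generated $\bar O$-module $\bar Q$. The elements $w_0,\dots,w_{k-1}$ form a system of parameters of $\bar O$ of
energies $-k,\dots,-1$. So $\bar O$ is free of rank $c$ over $\CC[[w_0,\dots,w_{k-1}]]$. The equalities
$\dim\bar Q/I^s\bar Q=c\,\dim A/A_+^s$ for all $s$ show that $\bar Q$ is also free of rank $c$ over this subring.
By the Auslander--Buchsbaum formula $\bar Q$ is free over $\bar O$, and its rank must be one.
The graded Nakayama lemma gives compatible surjections $O_s\to Q_s$. They are bijective modulo the positive coordinates, and hence bijective,
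because $Q_s$ is free over $O_+$.
\end{proof}

\begin{thm}\label{thm:koszul}
On the block $\la$, the $\de$-functor $M\mapsto\Hr^\bullet(W(M))$ is isomorphic to the cohomology of the Koszul complex
\[
\Big(\Psi M\ot\La^\bullet N,\ \sum_i\xi_i\ot\nu_i\Big).
\]
In particular, $\Hr^\bullet(V_U/IV_U)=O_1\ot\La^\bullet N$ and $\Hr^\bullet(V_U/\m V_U)=\La^\bullet N$, with $\vac$ corresponding to $1$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:res} and \ref{prop:rank}, in degree zero both sides equal $\varinjlim\Hom(O_s,\Psi M)$.
The first functor is effaceable by Proposition~\ref{prop:res}. So is the second: a discrete module $Q$ embeds into
the module of continuous linear maps $\Zc\to Q$, whose Koszul complex is exact in positive degrees because the $\xi_i$ are part of a coordinate system.
Effaceable $\de$-functors which agree in degree zero are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem B]
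We claim that $B^{\g[t]}=R$. As $B^{\g[t]}=B\cap R[w^{-1}]$, it suffices to check that $R\cap wB=wR$.
Take $\mu=(1)$. By Theorem~\ref{thm:koszul}, the map $O/wO\to V_U/wV_U$ is injective. So an element of $R\cap wB$ vanishes on a nonempty open subset of the
hypersurface $w=0$ in $\Spec P$. Since the determinant $w$ is irreducible, the element is divisible by $w$. In charge zero we get $\z=R_0$.

By the Cauchy formula, the Hilbert--Poincar\'e series of $R_0$ is
\[
\prod_{i=1}^\de\prod_{j\geq0}\frac1{1-q^{i+j}}\ \sum_{\ell(\mu)\leq n}s_\mu(1,q,q^2,\dots)\,s_\mu(q^{\de+1},q^{\de+2},\dots).
\]
To recognize it, cut a plane partition into diagonal slices as in \cite{or}; cf.\ \cite{bfm}. The condition $\pi_{m+1,n+1}=0$ says that the slice
$\mu=(\pi_{\de+j,j})_{j\geq1}$ has at most $n$ parts. The slices beyond $\mu$ contribute $s_\mu(1,q,\dots)$. The others contribute
\[
q^{\de|\mu|}\sum_\nu s_\nu(q,q^2,\dots)\,s_{\nu/\mu}(1,q,\dots,q^{\de-1}),
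\]
and the skew Cauchy identity turns this into the remaining factors.
\end{proof}

\section{Differential forms}\label{sec:forms}

In this section we prove the first and the last assertions of Theorem~C.

We start with some general facts; cf.\ \cite{ft}. The complex $C(V)$ is a differential graded vertex subalgebra of the tensor product of $V$ with
the commutative vertex superalgebra of ghosts, and each $C(M)$ is a module over it. The same applies to $V^\epsilon$ and to $V_U$.
For a class $\al\in\Hr^\bullet(V)$, each mode $\al_{(j)}$ is a morphism of $\de$-functors on $\Hr^\bullet=\Ext^\bullet(V,\,\cdot\,)$.
So it is determined by its action on $\Hr^0$. There $\al_{(j)}$ vanishes for $j\geq0$, and $\al_{(-1)}$ is the Yoneda product with $\al$.
Thus $\Hr^\bullet(V)$ is a commutative vertex superalgebra with the Yoneda product. The connecting map $d$ is a derivation of it, and this defines \eqref{ftmap}.

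Let $a\in\z$ and $j\in\ZZ$, and choose a $\g_0$-invariant lift $\tilde a\in V^\epsilon$. Then
\begin{equation}\label{ham}
\partial=\epsilon^{-1}\big[\,\cdot\,,\tilde a_{(j)}\big]
\end{equation}
is a continuous derivation of the completed enveloping algebra of $\wh\g$ which kills $\g_0$. For a spherical module $M$, the rule
$g(v,v')=(gv+\partial(g)v',gv')$ defines a self-extension $M^\partial$, functorial in $M$. For $M=V$ its connecting map sends $\vac$ to $d(a_{(j)}\vac)$.
The construction also applies to $\g_0$ and $a\in\z_0$. In that case $\partial$ restricts to $\{\,\cdot\,,a_{(j)}\}$ on $\Zg$.

The map $Y\to X$ identifies the open set $\{\bar w(z)\neq0\}$ with $X^\circ$. Over $U\cap X^\circ$ the localizations of $V_U$ and $V$ agree, because
$V_U[\bar w_j^{-1}]=V[(p_\mu\bar w_j)^{-1}]$.

\begin{lem}\label{lem:theta}
There is an $O$-linear map $\theta:\Om^1_O\to\Hr^1(V_U)$, preserving the energy, which agrees with \eqref{ftmap} on the forms $da$ with $a\in\z$.
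\end{lem}

\begin{proof}
Let $U'\subset U\cap X^\circ$ be the union of the sets $\{\bar w_j\neq0\}$ for $j\leq3$. By \eqref{cech}, the modules $O$ and $C^p(V_U)$ are equal to their sections over $U'$
and have no $H^1$ or $H^2$ there. We have $\Hr^0(V_U)=O$ by the proof of Theorem~B. The two hypercohomology spectral sequences
now identify $\Hr^1(V_U)$ with the space of sections of its sheaf over $U'$. On $U'$ the required map is given by \eqref{ftmap}.
\end{proof}

\begin{lem}\label{lem:nondeg}
The map $\bar\theta:\tg\to\Hr^1(V_U/\m V_U)=N$ induced by $\theta$ is bijective.
\end{lem}

\begin{proof}
For $\varphi\in\Zg$, its image in $O_2$ has a differential $d\varphi\in\Om^1_O\ot O_1$. So $\theta(d\varphi)$ is defined in
$\Hr^1(V_U/IV_U)=O_1\ot N$. Lift the $\xi_i$ to $\Zg$. We will show that
\begin{equation}\label{poisson}
\theta(d\varphi)=\sum_i\{\xi_i,\varphi\}\ot\nu_i\qquad\text{for}\quad\varphi=a_{(j)},\quad a\in\z_0.
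\end{equation}
By Theorem~\ref{thm:koszul}, the right side is the image of $\vac$ under the connecting map of the extension $W\big((M_1^\mu)^\partial\big)$.

Suppose first that $a\in\z$. The image in $V_0^\epsilon\ot\Fc$ of a lift of $a$ to $V^\epsilon$ differs from a lift to $V_0^\epsilon$ by a multiple of $\epsilon$.
Hence the derivations \eqref{ham} for $\g$ and for $\g_0$ are compatible with $\rho$ up to an inner derivation. They therefore give
the same extension of $\wh\g$-modules. By the functoriality with respect to $V\to W(M_1^\mu)$, the right side of \eqref{poisson} is the image of $d(a_{(j)}\vac)$,
as required.

In general, the difference of the $i$-th components of the two sides is a continuous derivation $\zeta:\Zg\to O_1$. So
$a\mapsto\zeta(a(z))$ is a derivation $\z_0\to O_1((z))$, and we have just seen that it vanishes on $\z$. By Lemma~\ref{lem:chart},
$\z_0\subset\z[\De^{-1}]$. The series $\De(z)=\bar w(z)w(z)$ is not a zero divisor in $O_1((z))$. Indeed, $w(z)$ is invertible, while
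$O_1$ is a polynomial ring in the $x_{a,j}$ over a subring and $\bar w_0$ is a determinant in these variables. Hence the derivation vanishes, and \eqref{poisson} holds.

The Poisson bracket of $\Zc$ is homogeneous and nondegenerate at the origin. So \eqref{poisson} shows that $\bar\theta$ is a
graded surjection. It is bijective because $\ch\tg=\ch N$.
\end{proof}

Number the coordinates $\varphi_1,\varphi_2,\dots$ of $U$, and choose homogeneous cocycles $\theta^i\in C^1(V_U)$ representing $\theta(d\varphi_i)$.
Equip $\Om^\bullet_O$ with the zero differential, and define an $O$-linear chain map
\[
\Theta:\Om_O^\bullet\to C(V_U),\qquad d\varphi_{i_1}\cdots d\varphi_{i_p}\mapsto\theta^{i_1}_{(-1)}\cdots\theta^{i_p}_{(-1)}\vac\qquad(i_1<\dots<i_p).
\]
Over $U\cap X^\circ$ it induces the map \eqref{ftmap}.

\begin{prop}\label{prop:local}
For every $\mu$ the map $\Theta$ is a quasi-isomorphism. Hence \eqref{ftmap} is an isomorphism over $X^\circ$.
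\end{prop}

\begin{proof}
For any $M$ in the block $\la$, the field $(p_\mu/w)(z)$ is invertible on $M$, since on the reduced subscheme it is $z^{-k}$ times an invertible power series.
So $W(M)$ is a $V_U$-module, and the operators $\theta^i_{(-1)}$ anticommute with the connecting maps of the functor $\Hr^\bullet(W(\,\cdot\,))$.
By Theorem~\ref{thm:koszul}, the exterior multiplication by any $\nu\in N$ on $\Hr^\bullet(V_U/\m V_U)=\La^\bullet N$ is such a connecting map.
It comes from the self-extension of the $\Zc$-module $\CC$ in the direction $\nu$. Therefore $\theta^i_{(-1)}$ acts on $\La^\bullet N$ as the multiplication by
its value at $1$, which is $\bar\theta(d\varphi_i)$. By Lemma~\ref{lem:nondeg}, $\Theta$ is a quasi-isomorphism modulo $\m$.
The graded $O_1$-module $\Hr^\bullet(V_U/IV_U)$ is free and bounded below, with the fiber $\La^\bullet N$. So by the Nakayama lemma $\Theta$ is a
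quasi-isomorphism modulo $I$.

We now use induction on $k=|\mu|$. Let $Q$ be the cone of $\Theta$. The sequences $(w_i)$ and $(\bar w_j)$ are regular on its terms.
For $i<k$, the set $\{w_i\neq0\}$ is covered by the charts $U_\nu$ with $|\nu|<k$. By the induction hypothesis, \eqref{ftmap} is an isomorphism over its intersection with $X^\circ$.
Thus $Q[w_i^{-1}]$ becomes acyclic when any $\bar w_j$ is inverted. The first part of Lemma~\ref{lem:depth}, applied to arbitrarily long segments of $(\bar w_j)$, shows that $Q[w_i^{-1}]$ is acyclic.
Since $Q/IQ$ is acyclic, the second part of that lemma shows that $Q$ is acyclic.
\end{proof}

To prove the irreducibility, take a $\CC$-point of $X^\circ$. It lies in some cell $Y_\mu$. By \eqref{split} and Proposition~\ref{prop:rank}, the fiber of $V$ at this point is
$W(M)$ with $\dim\Psi M=1$. So it is an irreducible $W$-module. We have $W\subset V[\De^{-1}]$, and $\De(z)$ acts on the fiber by a nonzero scalar series.
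Hence each $\wh\g$-submodule is a $W$-submodule, and the fiber is irreducible over $\wh\g$.

\section{Hodge decomposition}\label{sec:hodge}

Here we complete the proofs of Theorems A and C. All sheaves are on $X^\circ$, which is the union of the affine open sets $\{\De_i\neq0\}$.
If $(\De_i)$ is regular on a $\z$-module $M$, then its sheaf $\wt M$ satisfies
\begin{equation}\label{hartogs}
H^0(X^\circ,\wt M)=M\qquad\text{and}\qquad H^j(X^\circ,\wt M)=0\quad\text{for}\quad j>0.
\end{equation}
Indeed, by \eqref{cech} this holds in each given degree on the union of the first $r$ open sets when $r$ is large, and we pass to the limit by the Milnor exact sequence.

Let $\Vc$ and $\Cc$ be the localizations of $V$ and $C(V)$. By \eqref{hartogs} and Propositions~\ref{prop:B} and \ref{prop:local},
\[
\Hr^\bullet(V)=\mathbb H^\bullet(X^\circ,\Cc)\qquad\text{and}\qquad\Hc^i(\Cc)=\Om^i.
\]
The $(-1)$-st product is a map of complexes of sheaves $\Cc\ot_\CC\Cc\to\Cc$. So we have a multiplicative spectral sequence, compatible with the energy,
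\begin{equation}\label{ss}
H^j(X^\circ,\Om^i)\ \Longrightarrow\ \Hr^{i+j}(V).
\end{equation}

\begin{lem}\label{lem:cartan}
The bigraded algebra $\bigoplus H^j(X^\circ,\Om^i)$ is isomorphic to $\bigoplus\Hr^{i,j}$.
The sheaves $\Hc om(\Om^1,\Oc)$ and $\Hc om(\Om^1\ot\Om^1,\Oc)$ have no higher cohomology.
\end{lem}

\begin{proof}
Over $X^\circ$ the map $\Spec P\to X$ is a principal $\GL_n$-bundle. The vector bundle associated with a representation $F$ is the sheaf of the module
$(P\ot F)^{\GL_n}$, so \eqref{hartogs} applies to it. Let $\Ec$ and $\Gc$ be obtained by descent from $\Om_P^1$ and $P\ot\gl_n^*$. Both are direct sums of
associated bundles of finite rank. The exact sequence $0\to\Om^1\to\Ec\to\Gc\to0$ gives multiplicative acyclic resolutions
\[
0\to\Om^i\to\La^i\Ec\to\La^{i-1}\Ec\ot\Gc\to\dots\to\Sr^i\Gc\to0.
\]
Their global sections form the complexes $\Kc^{i,\bullet}$, which proves the first claim.

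Let $\mathcal M$ be $\Om^1$ or $\Om^1\ot\Om^1$. It has a finite right resolution by direct sums of associated bundles of finite rank. The functors $\Ext^j(\,\cdot\,,\Oc)$ with $j>0$ vanish on
such sums, and hence on $\mathcal M$. They also vanish over every affine open set on which $\mathcal M$ is free. Therefore
$H^j\big(X^\circ,\Hc om(\mathcal M,\Oc)\big)=\Ext^j(\mathcal M,\Oc)=0$.
\end{proof}

It remains to split the complex $\Cc$. Its product is not $\Oc$-bilinear, so the argument of Deligne and Illusie~\cite{di} does not apply directly.
We replace the product by an extension, in the spirit of \cite{ac}.

\begin{lem}\label{lem:glue}
There is an exact sequence
\begin{equation}\label{univ}
0\to\Vc\to\Vc'\to\Om^1\ot\Vc\to0
\end{equation}
of quasi-coherent sheaves with $\Oc$-linear $\wh\g$-actions, spherical on affine open sets, whose connecting map
$\Om^1\ot\Hc^0(\Cc)\to\Hc^1(\Cc)$ is the identity map of $\Om^1$.
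\end{lem}

\begin{proof}
Such sequences exist locally. Indeed, $\Om^1$ locally has a basis of the form $\{da\}$ with $a\in\z$. For each such $a$ take the extension $V^\partial$ given by \eqref{ham} with $j=-1$.
By functoriality it carries a commuting action of $\z$. Localize these extensions, take their direct sum, and push it out along the summation map.

The Baer difference of two local solutions is an extension \eqref{univ} with the zero connecting map. In it, for a local form $\omega$, the section $\omega\ot\vac$ lifts to a
$\g[t]$-invariant section $\tilde\omega$. On invariant sections, $a\mapsto a_{(-1)}$ is an action of the algebra $\z$ which commutes with that of $\Oc$. Hence
\[
\beta(a,\omega)=a_{(-1)}\tilde\omega-a\,\tilde\omega\in\Oc
\]
is independent of the lift, is linear in $\omega$, and is a derivation in $a$. So $\beta$ is a section of $\Hc om(\Om^1\ot\Om^1,\Oc)$.
If $\beta=0$, choose the lift to be locally $\Oc$-linear. Then $\omega\ot v\mapsto v_{(-1)}\tilde\omega$ is well defined on $\Om^1\ot_\z V$ and splits the extension.
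Every $\beta$ occurs: take the direct sum of $\wh\g$-modules $\Vc\oplus(\Om^1\ot\Vc)$, and let $a\in\Oc$ act by
\[
(v',\omega\ot v)\mapsto\big(av'-\beta(a,\omega)v,\ a\omega\ot v\big).
\]

Thus the local isomorphism classes of solutions form a torsor over $\Hc om(\Om^1\ot\Om^1,\Oc)$. By Lemma~\ref{lem:cartan} it has a global section.
The sheaf of automorphisms of a solution is $\Hc om(\Om^1,\Oc)$, because $\Hc^0(\Cc)=\Oc$. So the obstruction to gluing the solutions in the chosen class lies in $H^2$ of
this sheaf, which vanishes by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorems A and C]
Passing to cochains in \eqref{univ} gives a morphism $\Om^1\ot\Cc[-1]\to\Cc$ in the derived category of $\Oc$-modules.
On cohomology it supercommutes with the operators $\al_{(-1)}$ for $\al\in\Hr^\bullet(V)$. Hence, up to a sign, it induces the exterior product
$\Om^1\ot\Om^{i-1}\to\Om^i$. Iterate this morphism, starting from the unit $\Oc\to\Cc$, and restrict to skew-symmetric tensors. We obtain morphisms
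\[
\Om^i[-i]\to(\Om^1)^{\ot i}[-i]\to\Cc
\]
which are isomorphisms on $\Hc^i$. Therefore $\Cc\cong\bigoplus_i\Om^i[-i]$, and taking hypercohomology completes the proof of Theorem~C.
In particular, \eqref{ss} degenerates and its filtration splits over $\z$. Together with Lemma~\ref{lem:cartan} this gives Theorem~A.
\end{proof}

\begin{example}\label{ex:one}
Let $n=1$. Then $\Kc=\Om_P^{\GL_1}[c]$ with $c$ of bidegree $(1,1)$. The differential is $c\,\iota_0$, where $\iota_0$ is the contraction with the vector field
which scales $x$ and $y$ oppositely. This contraction is the Koszul differential of the variables $T^rx$ and $T^ry$.
Let $\Om_{\rm bas}$ be the algebra of invariant forms killed by $\iota_0$. We obtain an isomorphism of graded spaces
\[
\Ext^\bullet(V,V)\cong\Om^\bullet_{\rm bas}\oplus\bigoplus_{j\geq1}c^{\,j}\,\Om^\bullet_{\CC[T^ru_i]},\qquad\deg c=2.
\]
For $\gl(1|1)$ the second summand has energy zero, so the product is determined as well. The derived center is the quotient of
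$\Om^\bullet_{\rm bas}[c]$ by the relations $c\,\omega=0$ for all $\omega$ of positive energy. The form
\[
\iota_0\big(dx\wedge d(Tx)\wedge dy\wedge d(Ty)\big)
\]
gives a nonzero class of energy $4$ in $\Ext^3(V,V)$. It is quadratic in the $x$-variables, whereas a product of three invariant $1$-forms is at least cubic in them.
So this class does not lie in the subalgebra generated by $\Ext^0$, $\Ext^1$ and $c$.
\end{example}

\end{document}
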